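# The Pressure Function for Products of Hölder Continuous Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a Hölder continuous function from a subshift of finite type to the real or complex $d\times d$ matrices, and let $P(q)$ be its pressure function. With no further assumption on $M$, we prove that there are only finitely many ergodic equilibrium states for each $q>0$, and that $P$ is real analytic on $(0,\infty)$ outside a discrete set. If the shift is one-sided and the matrices are invertible, there are at most $d$ such states, and irreducibility gives uniqueness and analyticity for all $q>0$. The bound $d$ fails for two-sided shifts. As a special case, the pressure function of an irreducible family of non-negative matrices, shown to be differentiable by Feng and Lau, is real analytic for $q>0$.

## 1. Introduction

Let $\Sigma=\{1,\dots,m\}^{\mathbb N}$, let $\sigma$ denote the shift, and let $A$ be a primitive $m\times m$ matrix of zeros and ones. We write $X$ for either the one-sided subshift $\Sigma_A$ or the two-sided subshift $\hat\Sigma_A$. Let $M$ be a Hölder continuous function from $X$ to the $d\times d$ matrices over $\mathbb K=\mathbb R$ or $\mathbb C$, with the Euclidean operator norm. For a word $I$ of length $|I|=n$, put $[I]=\{x:x_1\cdots x_n=I\}$ and
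$$M^n(x)=M(x)M(\sigma x)\cdots M(\sigma^{n-1}x),\qquad s(I)=\sup_{x\in[I]}\|M^n(x)\|,$$
with $s(I)=0$ if $[I]$ is empty. The pressure function is
$$P(q)=\lim_{n\to\infty}\frac1n\log\sum_{|I|=n}s(I)^q,\qquad q>0. \tag{1.1}$$

For an invariant probability measure $\mu$, let $h(\mu)$ be its entropy and let $\lambda(\mu)=\lim\frac1n\int\log\|M^n\|\,d\mu\in[-\infty,\infty)$. The variational principle of Cao, Feng and Huang [CFH] states that
$$P(q)=\max_\mu\,\{h(\mu)+q\lambda(\mu)\}. \tag{1.2}$$
It holds for any submultiplicative sequence of non-negative continuous functions in place of $\|M^n\|$. The maximizing measures are the *equilibrium states* at $q$, and almost all their ergodic components are again equilibrium states. We always exclude the degenerate case $P\equiv-\infty$, so that $P$ is finite and convex.

Feng and Lau [FL] proved that a positive $M$ has a unique Gibbs measure and that $P$ is differentiable for $q\ne0$. They obtained the same conclusions for $q>0$ when $M$ is non-negative and satisfies

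(H1) $M(x)=M_{x_1}$ depends only on $x_1$;

(H2) for some $r$ and all $i,j$, the sum of the products $M_K$ over the words $K$ with $1\le|K|\le r$ and $iKj$ admissible is a positive matrix.

Later work has gone in two directions. Under (H1) on the full shift, Feng [F2] and Feng and Käenmäki [FK] removed non-negativity. There are then at most $d$ ergodic equilibrium states, and only one if the $M_i$ have no common invariant subspace. Guivarc'h and Le Page [GL] proved analyticity for $q>0$ for invertible, strongly irreducible, proximal families. Hautecœur [H] extended this to irreducible families for which some sequence of normalized products tends to a matrix of rank one.

Without (H1), the general results known to us concern invertible cocycles with holonomies, such as fiber-bunched ones. Park [P] proved uniqueness for typical fiber-bunched cocycles. Butler and Park [BP] bounded the number of ergodic equilibrium states by two for $GL_2(\mathbb R)$-cocycles with canonical holonomies. For typical fiber-bunched cocycles, $P$ is analytic near $q=0$ ([PP], [MV]).

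In all these settings $\|M^n(x)\|$ has bounded distortion on cylinders. Our purpose is to treat every Hölder continuous $M$. For an invariant measure $\mu$ and $t>0$ write
$$R_\mu(t)=\lim_{n\to\infty}\frac1n\log\sum_{|I|=n}\mu[I]^t .$$

**Theorem 1.1.** *Let $M$ be any Hölder continuous matrix-valued function on $\Sigma_A$ or $\hat\Sigma_A$, and let $q>0$. Then there are only finitely many ergodic equilibrium states $\mu_1,\dots,\mu_k$ at $q$. For $t$ near $1$ the limits $R_{\mu_j}(t)$ exist and are real analytic, and*
$$P(tq)=tP(q)+\max_{1\le j\le k}R_{\mu_j}(t). \tag{1.3}$$

**Theorem 1.2.** *Under the same assumption, $P$ is real analytic on $(0,\infty)$ outside a set with no accumulation point in $(0,\infty)$. It is real analytic at every $q>0$ at which the equilibrium state is unique.*

The next corollary strengthens [FL, Theorem 3.3]. For finite families it also removes the rank one hypothesis from [H].

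**Corollary 1.3.** *The function $P$ is real analytic on $(0,\infty)$ if $M$ is non-negative and satisfies (H1) and (H2). The same holds if $X=\Sigma$, (H1) holds, and the $M_i$ have no common invariant subspace other than $0$ and $\mathbb K^d$.*

For invertible matrices we can say more. We call an invertible $M$ on $\Sigma_A$ *irreducible* if there is no Hölder continuous family of subspaces $E(x)\subset\mathbb K^d$, of constant dimension strictly between $0$ and $d$, with $M(x)E(\sigma x)=E(x)$.

**Theorem 1.4.** *Let $M:\Sigma_A\to GL_d(\mathbb K)$ be Hölder continuous.*

(i) *There are at most $d$ ergodic equilibrium states at each $q>0$, and $P$ is the maximum of at most $d$ real analytic functions on $(0,\infty)$.*

(ii) *If $M$ is irreducible, then $P$ is real analytic on $(0,\infty)$, and at each $q>0$ there is a unique equilibrium state $\mu_q$. It has full support. There are constants $C$ and $C_\varepsilon$ $(\varepsilon>0)$ such that, for all $n$ and all words $I$ of length $n$,*
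$$\mu_q[I]\le Ce^{-nP(q)}s(I)^q,\qquad \sum_{|J|=n}\big(e^{-nP(q)}s(J)^q-C_\varepsilon\,\mu_q[J]\big)^+\le\varepsilon. \tag{1.4}$$

The inequalities (1.4) take the place of the Gibbs property. The bound $d$ is attained. No bound in terms of $d$ holds for singular matrices, or for invertible matrices over a two-sided shift. The range $q>0$ cannot be enlarged in Corollary 1.3.

The main idea is to replace $M$ by $m$ operators on an infinite-dimensional space. This restores (H1), and long products of these operators are close to finite rank after summation over all words. That is enough for an analogue of the block triangular decomposition in [FK]. The pressure of an irreducible block turns out to be determined, near $q$, by its equilibrium state at $q$. We may therefore pass to an exterior power of $M$ whose top exponent is simple, where a transfer operator as in [GL] and [H] is quasi-compact.

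We prove the decomposition in Section 2 and study the irreducible blocks in Section 3. Theorems 1.1 and 1.2 and Corollary 1.3 are proved in Section 4, and Theorem 1.4 in Section 5. Section 6 contains examples and open questions.

## 2. Quasi-compact tuples of operators

In this section $B$ is a reflexive Banach space over $\mathbb K$, and $T=(T_1,\dots,T_m)$ is a tuple of bounded operators on $B$. Functionals are written on the left, so $wSv=w(Sv)$ for $w\in B^*$. For $I=i_1\cdots i_n$ let $T_I=T_{i_1}\cdots T_{i_n}$, the empty word giving the identity. Put
$$Z_n(q)=\sum_{|I|=n}\|T_I\|^q,\qquad P_T(q)=\lim_{n\to\infty}\frac1n\log Z_n(q).$$
Submultiplicativity gives $Z_n(q)\ge e^{nP_T(q)}$. The exponent $\lambda_T(\mu)$ and the equilibrium states of $T$ are defined as in Section 1, using the functions $\|T_{x_1\cdots x_n}\|$ on $\Sigma$. The letter $C$ denotes constants which may change from line to line.

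Invariant subspaces are always closed. If $V'\subset V$ are invariant, the tuple induced on $V/V'$ is called a *factor*. Its norms, pressure and exponents carry the subscript $V/V'$. A tuple is *irreducible* if its only invariant subspaces are $0$ and the whole space.

For an operator $S$, let $\chi(S)$ be the infimum of the $\rho$ such that the images of the unit balls under $S$ and under $S^*$ can both be covered by finitely many closed balls of radius $\rho$. We use three properties.

- $\chi(S)\le\|S-S'\|$ whenever $S'$ has finite rank.
- Passing from $B$ to $V/V'$ at most doubles $\chi$. Indeed, doubling the radius lets us move the centres into $V$, and the dual of $V/V'$ is $V'^\perp/V^\perp$.
- If a net $u_a$ in the unit ball converges weakly to $u$, then
$$\limsup\|S(u_a-u)\|\le2\chi(S). \tag{2.1}$$
Indeed, a closed ball that contains a subnet of $Su_a$ also contains $Su$.

We say that $T$ is *quasi-compact at $q$* if
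$$\limsup_{n\to\infty}\frac1n\log\sum_{|I|=n}\chi(T_I)^q<P_T(q).$$
By Hölder's inequality, each side is either identically $-\infty$ or a finite convex function of $q>0$. Hence this condition is open in $q$.

**Lemma 2.1.** *Let $f_n\ge0$ be a submultiplicative sequence of continuous functions on a subshift, let $\mu$ be invariant, and let $a>\lim\frac1n\int\log f_n\,d\mu$. Then there is a locally constant $g$ with $\int g\,d\mu<a$ such that $f_n\le C\exp\sum_{k<n}g\circ\sigma^k$ for all $n$.*

**Proof.** Choose $N$ with $\frac1N\int\log f_N\,d\mu<a$. By monotone convergence and uniform approximation, there is a locally constant $g\ge\frac1N\log f_N$ with $\int g\,d\mu<a$. For each $0\le j<N$, cut $[0,n)$ into blocks of length $N$ starting at positions congruent to $j$ modulo $N$, together with two shorter end blocks. Apply submultiplicativity, take logarithms, and average over $j$. $\square$

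**Lemma 2.2.** *If $V$ is invariant and $\mu$ is ergodic, then $\lambda_T(\mu)=\max\{\lambda_V(\mu),\lambda_{B/V}(\mu)\}$. Consequently $P_T=\max\{P_V,P_{B/V}\}$.*

**Proof.** Only the upper bound for $\lambda_T$ needs proof. Let $\|v\|\le1$ and $I=i_1\cdots i_n$. Put $u_n=v$, and for $k<n$ let $u_k$ be an element of least norm in $T_{i_{k+1}\cdots i_n}v+V$. Then $T_{i_k}u_k-u_{k-1}\in V$ and
$$T_Iv=u_0+\sum_{k=1}^nT_{i_1\cdots i_{k-1}}(T_{i_k}u_k-u_{k-1}).$$
Therefore
$$\|T_I\|\le\|T_I\|_{B/V}+C\sum_{k=1}^n\|T_{i_1\cdots i_{k-1}}\|_V\,\|T_{i_{k+1}\cdots i_n}\|_{B/V}.$$
Let $a$ exceed both $\lambda_V(\mu)$ and $\lambda_{B/V}(\mu)$, and take $I=x_1\cdots x_n$. By Lemma 2.1 and the ergodic theorem, for almost every $x$ each term is at most $e^{na+o(n)}$, uniformly in $k$. Thus $\lambda_T(\mu)\le a$. The statement on pressures follows from (1.2). $\square$

**Proposition 2.3.** *Let $T$ be quasi-compact at $q$, and call a factor critical if its pressure at $q$ equals $P_T(q)$. There is a finite chain of invariant subspaces $0=V_0\subset\dots\subset V_l=B$ in which every critical factor $V_j/V_{j-1}$ is irreducible.*

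*These critical factors are quasi-compact at $q$. Near $q$, the function $P_T$ is the maximum of their pressures. An ergodic measure is an equilibrium state of $T$ at $q$ if and only if it is one for some critical factor of the chain.*

**Proof.** Rescale so that $P_T(q)=0$. Then $V/V'$ is critical if and only if $\sum_{|I|=n}\|T_I\|^q_{V/V'}\ge1$ for all $n$.

We first bound the number of critical factors in a chain. Fix $n$ and numbers $\rho_I>\chi(T_I)$ with $\sum_{|I|=n}(2\rho_I)^q<1$. For each $I$, cover the image of the unit ball under $T_I$ by finitely many balls of radius $\rho_I$. If $V/V'$ is critical, there are $I$ and $v\in V$ with $\|v\|\le1$ and $\operatorname{dist}(T_Iv,V')>2\rho_I$. Two factors of one chain that give the same $I$ yield points $T_Iv$ more than $2\rho_I$ apart. So the number of critical factors is at most the total number of balls.

Next we show that a critical $V/V'$ contains an irreducible critical factor. Let $(W_a)$ be a totally ordered family of invariant subspaces between $V'$ and $V$ with each $W_a/V'$ critical, and let $W=\bigcap W_a$. Take a weak cluster point of nearly extremal unit vectors of the $W_a$. It lies in $W$, and (2.1) gives
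$$\inf_a\|T_I\|_{W_a/V'}\le\|T_I\|_{W/V'}+2\chi(T_I).$$
Since $\sum_{|I|=n}\chi(T_I)^q\to0$, the factor $W/V'$ is critical. By Zorn's lemma there is a minimal $V_+\subset V$ with $V_+/V'$ critical.

Now let $(W_a)$ be a totally ordered family between $V'$ and $V_+$ with each $V_+/W_a$ critical, and let $W=\overline{\bigcup W_a}$. For each $u$ we have $\operatorname{dist}(u,W_a)\downarrow\operatorname{dist}(u,W)$. Apply this to a finite net in the image under $T_I$ of the unit ball of $V_+$. We get
$$\inf_a\|T_I\|_{V_+/W_a}\le\|T_I\|_{V_+/W}+2\chi(T_I),$$
so $V_+/W$ is critical. Hence there is a maximal $V_-\supset V'$ with $V_+/V_-$ critical. If an invariant $W$ lay strictly between $V_-$ and $V_+$, neither $W/V_-$ nor $V_+/W$ would be critical, contrary to Lemma 2.2. Thus $V_+/V_-$ is irreducible.

Choose a finite chain with the largest possible number of irreducible critical factors. It has no other critical factor, since such a factor could be refined. The remaining assertions follow from the second property of $\chi$, Lemma 2.2, and the continuity of pressure functions. $\square$

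## 3. Irreducible tuples of operators

In this section $T$ is irreducible and quasi-compact at a fixed $q>0$, and is rescaled so that $P_T(q)=0$. We write $Z_n=Z_n(q)$, so $Z_n\ge1$. By reflexivity the adjoint tuple is also irreducible and quasi-compact at $q$. Each statement about $B$ therefore has a counterpart for $B^*$.

The first lemma reduces norms to finitely many matrix coefficients.

**Lemma 3.1.** *Let $T$ be quasi-compact at $p$, and let $\varepsilon>0$. There are $N\ge1$, a finite set $\Gamma\subset B^*\times B$, and numbers $\varepsilon_{JK}>0$ for $|J|=|K|=N$ with $\sum\varepsilon_{JK}\le\varepsilon e^{2NP_T(p)}$, such that every bounded operator $S$ satisfies*
$$\|T_JST_K\|^p\le\varepsilon_{JK}\|S\|^p+\sum_{(w,v)\in\Gamma}|wSv|^p. \tag{3.1}$$

**Proof.** Take $\rho_J$ slightly larger than $\chi(T_J)$. For unit vectors $w,v$, the functional $wT_J$ is within $\rho_J$ of one of finitely many $w'$, and $T_Kv$ is within $\rho_K$ of one of finitely many $v'$. Hence
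$$|wT_JST_Kv|\le|w'Sv'|+\big(\rho_J\|T_K\|+\|T_J\|\rho_K+\rho_J\rho_K\big)\|S\|.$$
Let $\Gamma$ consist of all the pairs $(2w',v')$, and let $\varepsilon_{JK}$ be the $p$-th power of twice the bracket. Quasi-compactness gives the bound on $\sum\varepsilon_{JK}$ when $N$ is large. $\square$

Taking $p=q$, $\varepsilon=\frac12$ and $S=T_I$, we obtain $N$ and $\Gamma$ such that, for all $n$,
$$Z_{n+2N}\le\tfrac12Z_n+m^{2N}\sum_{(w,v)\in\Gamma}\ \sum_{|I|=n}|wT_Iv|^q. \tag{3.2}$$

We call $F:B\to[0,\infty)$ a *gauge* if
$$F(cv)=|c|^qF(v),\quad F(v)\le C\|v\|^q,\quad F(u+v)\le2^q\big(F(u)+F(v)\big),\quad F(v)=\sum_iF(T_iv).$$
The zero set of a gauge is a closed invariant subspace. So a nonzero gauge vanishes only at $0$.

**Lemma 3.2.** *Let $F$ be a nonzero gauge, let $w\in B^*$, and let $\varepsilon>0$. There is $C$ such that $|wu|^q\le\varepsilon\|u\|^q+CF(u)$ for all $u\in B$.*

**Proof.** Otherwise there are unit vectors $u_n$ with $F(u_n)\to0$ and $|wu_n|^q>\varepsilon$. We may assume that $u_n\to u$ weakly, and then $u\ne0$. For every $N$, (2.1) gives
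$$\limsup_nF(u-u_n)=\limsup_n\sum_{|J|=N}F\big(T_J(u-u_n)\big)\le C\sum_{|J|=N}\chi(T_J)^q.$$
Letting $N\to\infty$ shows that $F(u-u_n)\to0$. Hence $F(u)=0$, a contradiction. $\square$

We construct gauges by Abel summation. The series $Z(\tau)=\sum_{n\ge0}\tau^nZ_n$ converges for $0<\tau<1$ and tends to infinity as $\tau\uparrow1$. Fix an ultrafilter on $(0,1)$ converging to $1$. For a function $g$ on words with $|g(J)|\le C\|T_J\|^q$, take the limit along it:
$$\langle g(J)\rangle_J=\lim_\tau\frac1{Z(\tau)}\sum_J\tau^{|J|}g(J).$$
This average is linear and positive, and $\langle\|T_J\|^q\rangle_J=1$. Since $Z(\tau)\to\infty$, it is unchanged when $g(J)$ is replaced by $\sum_ig(iJ)$ or by $\sum_ig(Ji)$. Define
$$F(v)=\langle\|T_Jv\|^q\rangle_J,\qquad F^*(w)=\langle\|wT_K\|^q\rangle_K,\qquad \Psi(S)=\big\langle\langle\|T_JST_K\|^q\rangle_J\big\rangle_K.$$
Then $F$ and $F^*$ are gauges on $B$ and $B^*$. Moreover $\Psi(S)\le\|S\|^q$ and $\Psi(S)=\sum_i\Psi(T_iS)=\sum_i\Psi(ST_i)$.

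**Lemma 3.3.** *The gauges $F$ and $F^*$ are nonzero, and $\bar Z=\sup_nZ_n$ is finite. For all $w\in B^*$, $v\in B$ and $\varepsilon>0$ there is $C$ such that every bounded $S$ satisfies*
$$|wSv|^q\le\varepsilon\|S\|^q+C\Psi(S). \tag{3.3}$$

**Proof.** Averaging (3.2) shows that $\langle|wT_Iv|^q\rangle_I>0$ for some $(w,v)\in\Gamma$. So $F(v)>0$ and $F^*(w)>0$.

Lemma 3.2 now gives $\sum_{|I|=n}|wT_Iv|^q\le\varepsilon\|v\|^qZ_n+CF(v)$. For small $\varepsilon$, (3.2) becomes $Z_{n+2N}\le\frac34Z_n+C$. Hence $\bar Z<\infty$.

Finally apply Lemma 3.2 to $ST_Ku$, take the supremum over unit vectors $u$, and average over $K$. For any $\varepsilon_1>0$ this gives $F^*(wS)\le\varepsilon_1\|S\|^q+C_1\Psi(S)$. The counterpart of Lemma 3.2 for $B^*$ gives $|wSv|^q\le\varepsilon_2\|wS\|^q+C_2F^*(wS)$. Choosing first $\varepsilon_2$ and then $\varepsilon_1$ proves (3.3). $\square$

By (3.3), $\Psi(S)=0$ only when $S=0$. Thus
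$$\mu[I]=\Psi(T_I)/\Psi(\mathrm{Id}) \tag{3.4}$$
defines an invariant probability measure on $\Sigma$. It satisfies $\mu[I]\le C\|T_I\|^q$, and $\mu[I]=0$ only when $T_I=0$. The upper bound gives $\sum_{|I|=n}\mu[I]\log(\|T_I\|^q/\mu[I])\ge-\log C$, so $\mu$ is an equilibrium state.

**Proposition 3.4.** (i) *For each $\varepsilon>0$ there is $C_\varepsilon$ such that $\sum_{|I|=n}(\|T_I\|^q-C_\varepsilon\mu[I])^+\le\varepsilon$ for all $n$.*

(ii) *For $t$ near $1$, the limit $R_\mu(t)$ exists and equals $P_T(tq)$.*

**Proof.** Let $T$ be quasi-compact at $p=tq$, and use the notation of Lemma 3.1. We claim that for some $C$ and all $J,K,S$,
$$\|T_JST_K\|^p\le2^{p+1}\varepsilon_{JK}\|S\|^p+C\Psi(T_JST_K)^t.$$
If not, there are $J,K$ and operators $S_n$ of norm one with $\|T_JS_nT_K\|^p>2^{p+1}\varepsilon_{JK}$ and $\Psi(T_JS_nT_K)\to0$. Since $B$ is reflexive, $(S_n)$ has a cluster point $S$ in the weak operator topology, with $\|S\|\le1$. By (3.3), $T_JST_K=0$. Applying (3.1) to $S_n-S$ gives $\liminf\|T_JS_nT_K\|^p\le2^p\varepsilon_{JK}$, a contradiction.

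Summing the claim over all products $S$ of length $n$, we obtain
$$\sum_{|I|=n+2N}\big(\|T_I\|^p-C\mu[I]^t\big)^+\le2^{p+1}\varepsilon\,e^{2NP_T(p)}Z_n(p). \tag{3.5}$$
For $t=1$ this proves (i), because $\bar Z<\infty$ and the finitely many words shorter than $2N$ are handled by enlarging $C$.

For (ii), Lemma 3.3 applied at $p$ to the rescaled tuple gives $e^{nP_T(p)}\le Z_n(p)\le Ce^{nP_T(p)}$. So (3.5) with small $\varepsilon$ gives $\sum_{|I|=n}\mu[I]^t\ge C^{-1}e^{nP_T(p)}$ for large $n$. The opposite bound follows from $\mu[I]\le C\|T_I\|^q$. $\square$

Without the normalization $P_T(q)=0$, part (ii) reads
$$P_T(tq)=tP_T(q)+R_\mu(t). \tag{3.6}$$

**Proposition 3.5.** *The measure $\mu$ is the only equilibrium state of $T$ at $q$.*

**Proof.** We begin with Bowen's entropy estimate [B]. Let $\nu$ be an equilibrium state, and let $\mathcal W$ be a set of words of length $n$ whose cylinders have total $\nu$-measure $\beta>0$. By subadditivity and Jensen's inequality,
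$$0\le\sum_{|I|=n}\nu[I]\log\frac{\|T_I\|^q}{\nu[I]}\le\log2+\beta\log\sum_{I\in\mathcal W}\|T_I\|^q+\log\bar Z.$$
Hence
$$\sum_{I\in\mathcal W}\|T_I\|^q\ge(2\bar Z)^{-1/\beta}. \tag{3.7}$$

A gauge $G$ on $B^*$ defines finite measures $\pi_w$ on $\Sigma$ by $\pi_w[I]=G(wT_I)$. We claim that if $G\neq0$, then a Borel set $D$ that is null for every $\pi_w$ is null for every equilibrium state $\nu$.

We may assume that $D$ is compact. Let $D_n$ be the set of words of length $n$ whose cylinders meet $D$. Then $\sum_{I\in D_n}G(wT_I)\to0$ for every $w$. Lemma 3.2 for $B^*$ and the finiteness of $\bar Z$ give $\sum_{I\in D_n}|wT_Iv|^q\to0$ for all $w,v$. By Lemma 3.1, for each $\varepsilon>0$ there is $N$ with
$$\limsup_n\sum_{|J|=|K|=N}\ \sum_{I\in D_n}\|T_{JIK}\|^q\le\varepsilon\bar Z.$$
These words $JIK$ have total $\nu$-measure at least $\nu(D)$. Since $\varepsilon$ is arbitrary, (3.7) forces $\nu(D)=0$. This proves the claim.

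Suppose that $\nu\ne\nu'$ are ergodic equilibrium states, and let $D$ be the set of points generic for $\nu$. Then $\sigma^{-1}D=D$, $\nu(D)=1$ and $\nu'(D^c)=1$. Take the measures $\pi_w$ defined by $F^*$. The relations
$$\pi_{w+w'}\le2^q(\pi_w+\pi_{w'}),\qquad \pi_{wT_I}(\,\cdot\,)=\pi_w\big([I]\cap\sigma^{-|I|}(\,\cdot\,)\big)$$
hold on cylinders, hence on Borel sets. So $w\mapsto\pi_w(D)$ and $w\mapsto\pi_w(D^c)$ are gauges, and the measures they define are the restrictions of $\pi_w$ to $D$ and to $D^c$. One of these two gauges is nonzero. The claim then gives $\nu'(D^c)=0$ or $\nu(D)=0$, a contradiction. $\square$

We turn to analyticity. For $u,v\in B$ and an operator $S$, put
$$|u\wedge v|=\sup_{\|w\|,\|w'\|\le1}|(wu)(w'v)-(wv)(w'u)|,\qquad \omega(S)=\sup_{\|u\|,\|v\|\le1}|Su\wedge Sv|.$$
Then $\omega(S)\le2\|S\|^2$, and $\omega$ does not increase on passing to a factor. If $S'$ has rank at most one, then
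$$\omega(S)\le6\|S\|\,\|S-S'\|. \tag{3.8}$$
This is trivial when $\|S-S'\|>\|S\|$, and otherwise follows by expanding $S=S'+(S-S')$.

Let $u,v$ be unit vectors. Taking $w$ to be a norming functional for $u$ gives $\|v-(wv)u\|\le|u\wedge v|$. It follows that $|Su\wedge Sv|\le\omega(S)|u\wedge v|$, and that $\|v-cu\|\le2|u\wedge v|$ for some $c$ with $|c|=1$.

**Proposition 3.6.** *Suppose that $\omega(T_{x_1\cdots x_n})/\|T_{x_1\cdots x_n}\|^2\to0$ in $\mu$-measure. Then $P_T$ is real analytic near $q$.*

**Proof.** Let $\alpha=\min\{1,q/3\}$. Let $\mathcal H$ be the Banach space of bounded functions $\phi:B\setminus\{0\}\to\mathbb C$ satisfying
$$|\phi(u)-\phi(v)|\le[\phi]\Big(\frac{|u\wedge v|}{\|u\|\|v\|}\Big)^\alpha,$$
with norm $\|\phi\|_\infty+[\phi]$, where $[\phi]$ is the least such constant. These functions are constant on lines. For $\operatorname{Re}\zeta>2\alpha$ put
$$U_{S,\zeta}\phi(v)=\Big(\frac{\|Sv\|}{\|v\|}\Big)^\zeta\phi(Sv),\qquad \mathcal L_\zeta=\sum_iU_{T_i,\zeta},$$
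where the value is $0$ if $Sv=0$. Then $\mathcal L_\zeta^n=\sum_{|I|=n}U_{T_I,\zeta}$. Words with $T_I=0$ are omitted below.

*Step 1: quasi-compactness.* The following Hölder estimate is adapted from [H]. Let $u,v$ be unit vectors and $\rho=|u\wedge v|$. We may assume that $\|u-v\|\le2\rho$ and that $a=\|Su\|\le b=\|Sv\|$, with $b>0$. Put $p=\operatorname{Re}\zeta$ and write
$$U_{S,\zeta}\phi(v)-U_{S,\zeta}\phi(u)=(b^\zeta-a^\zeta)\phi(Sv)+a^\zeta\big(\phi(Sv)-\phi(Su)\big).$$
Since $|b^\zeta-a^\zeta|\le Cb^{p-\alpha}(b-a)^\alpha$, the modulus of this difference is at most
$$Cb^{p-\alpha}\|S\|^\alpha\rho^\alpha|\phi(Sv)|+\|S\|^{p-2\alpha}\omega(S)^\alpha\rho^\alpha[\phi]. \tag{3.9}$$
Thus $\|U_{S,\zeta}\|\le C\|S\|^p$, locally uniformly in $\zeta$. Each $\mathcal L_\zeta\phi(v)$ is holomorphic in $\zeta$, so Cauchy's formula shows that $\zeta\mapsto\mathcal L_\zeta$ is holomorphic in operator norm. Also $\sup_n\|\mathcal L_q^n\|\le C\bar Z$.

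For $S\ne0$, choose $u_S$ in the image of the unit sphere with $\|u_S\|\ge\|S\|/2$. Then
$$|\phi(Sv)-\phi(u_S)|\le[\phi]\Big(\frac{2\omega(S)}{b\|S\|}\Big)^\alpha.$$
Applying (3.9) to $\phi-\phi(u_S)$, we get
$$\|U_{S,q}\phi-\phi(u_S)U_{S,q}1\|\le C\|S\|^{q-2\alpha}\omega(S)^\alpha[\phi]. \tag{3.10}$$
So $\mathcal L_q^n$ is within $C\delta_n$ of an operator of finite rank, where
$$\delta_n=\sum_{|I|=n}\|T_I\|^q\big(\omega(T_I)/\|T_I\|^2\big)^\alpha.$$
The hypothesis and Proposition 3.4(i) give $\delta_n\to0$. Hence the essential spectral radius of $\mathcal L_q$ is less than $1$.

*Step 2: the eigenvalue $1$ is simple.* The positive function $\Phi(v)=F(v)/\|v\|^q$ is the average of the functions $U_{T_J,q}1$, so it belongs to $\mathcal H$. It is fixed by $\mathcal L_q$. Thus $1$ is an isolated eigenvalue of finite multiplicity. It is semisimple because $\mathcal L_q$ is power bounded.

Let $\phi$ be a real fixed function, with positive and negative parts $\phi_\pm$. The sequences $\mathcal L_q^n\phi_\pm$ are increasing and bounded. By (3.10),
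$$F_\pm(v):=\lim_n\|v\|^q\mathcal L_q^n\phi_\pm(v)=\lim_n\sum_{|I|=n}\phi_\pm(u_{T_I})\|T_Iv\|^q.$$
These two expressions show that $F_+$ and $F_-$ are gauges. Since $(F_+-F_-)(v)=\|v\|^q\phi(v)$,
$$2\sum_{|I|=n}\min(F_+,F_-)(T_Iv)=(F_++F_-)(v)-\|v\|^q\mathcal L_q^n|\phi|(v)\longrightarrow0.$$
If both gauges were nonzero, Lemma 3.2 would hold with $\min(F_+,F_-)$ in place of $F$. Then $\sum_{|I|=n}|wT_Iv|^q\to0$ for all $w,v$. This contradicts (3.2), because $1\le Z_n\le\bar Z$.

So no real fixed function takes both signs. Applying this to $\phi-c\Phi$ for all real $c$ shows that $\phi/\Phi$ is constant. Real and imaginary parts of fixed functions are fixed, so $1$ is algebraically simple.

*Step 3: perturbation.* For $\zeta$ near $q$, the spectrum of $\mathcal L_\zeta$ near $1$ consists of one eigenvalue, which is holomorphic in $\zeta$ [K, Chapter VII, §1.3]. For real $p$ near $q$, the construction of $\Phi$ at $p$ shows that $e^{P_T(p)}$ is an eigenvalue of $\mathcal L_p$. Since $P_T$ is continuous, it is this eigenvalue. $\square$

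## 4. Arbitrary matrices

In this section $M$ is any Hölder continuous matrix-valued function on $X$. We first reduce to the two-sided full shift.

Extend the entries of $M$ to Hölder continuous functions on the full shift, one-sided or two-sided as $X$ is, and multiply by $A_{x_1x_2}$. An ergodic measure not carried by $X$ then has exponent $-\infty$. By (1.2), the pressure and the equilibrium states are unchanged. A function on the one-sided shift is also a function on the two-sided shift, and we identify the invariant measures of the two shifts. Throughout this section $s(I)$ refers to the extended function.

Write a point as $y.z$, with past $y=\cdots x_{-1}x_0$ and future $z=x_1x_2\cdots$. Put $M_I(y,z)=M^{|I|}(y.Iz)$, so that
$$M_{IJ}(y,z)=M_I(y,Jz)M_J(yI,z). \tag{4.1}$$
For a function of $y$, of $z$, or of both, let $\operatorname{var}_k$ be its largest oscillation when the last $k$ symbols of $y$ and the first $k$ symbols of $z$ are fixed. Choose $\theta\in(0,1)$ with $\operatorname{var}_kM\le C\theta^{5k}$. For matrix functions $G(y,z)$ we use the submultiplicative norms
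$$|G|_\beta=\|G\|_\infty+\sup_{k\ge0}\theta^{-\beta k}\operatorname{var}_kG\qquad(\beta=4,5),$$
and we put $b(I)=|M_I|_5$.

**Lemma 4.1.** *For $q>0$ we have $\sum_{|I|=n}b(I)^q=e^{nP(q)+o(n)}$. If $\mu$ is ergodic, then $\frac1n\log b(x_1\cdots x_n)\to\lambda(\mu)$ almost everywhere.*

**Proof.** Changing the factors of $M_I$ one at a time gives
$$s(I)\le b(I)\le s(I)+C\sum_{k=1}^ns(i_1\cdots i_{k-1})\,s(i_{k+1}\cdots i_n).$$
The first assertion follows by summing $q$-th powers and using (1.1).

For the second, let $a>\lambda(\mu)$ and apply Lemma 2.1 to $\|M^n\|$. The function $g$ is locally constant, so its Birkhoff sums have bounded oscillation on cylinders. Hence $b(x_1\cdots x_n)\le Cn\exp\sum_{k<n}g(\sigma^kx)$, and the upper limit is at most $a$ almost everywhere. The lower bound follows from Kingman's theorem. $\square$

We now construct a space of objects which are regular functions of the past and distributions in the future. It is a symbolic analogue of the anisotropic spaces used for Anosov maps, as in [GoL].

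For a reflexive space $Y$, let $\mathcal B(Y)$ be the space of $Y$-valued functions of a one-sided sequence for which
$$\|u\|^2=\|u\|_\infty^2+\sum_{k\ge0}\theta^{-2k}(\operatorname{var}_ku)^2<\infty.$$
This space is reflexive. To see this, let $u_k(z)=u(z_1\cdots z_k111\cdots)$ and $u_{-1}=0$. Then
$$\|u_{k+1}-u_k\|_\infty\le\operatorname{var}_ku\le2\sum_{j>k}\|u_j-u_{j-1}\|_\infty.$$
By Young's inequality, $u\mapsto(\theta^{-k}(u_k-u_{k-1}))_{k\ge0}$ is an isomorphism onto a closed subspace of an $\ell^2$-sum of finite powers of $Y$.

Put $u^I(z)=u(Iz)$. Directly from the definition, for any $z_0$,
$$\|u^I\|\le\|u\|,\qquad \|u^I-u(Iz_0)\|\le2\theta^{|I|}\|u\|. \tag{4.2}$$
Also, multiplication by an operator-valued function $g$ has norm at most
$$C\big(\|g\|_\infty+\sup_k\theta^{-2k}\operatorname{var}_kg\big). \tag{4.3}$$
The same facts hold for functions of $y$, with $u(yI)$ in place of $u(Iz)$.

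Let $Y$ be the space $\mathcal B(\mathbb K^d)$ of row-vector functions $\phi(z)$, and let $B=\mathcal B(Y^*)$, in the variable $y$. For a word $I$, a matrix function $G$, and reference sequences $y_0,z_0$, define operators on $B$ by
$$\begin{aligned}
(\Theta_I(G)u)(y)(\phi)&=u(yI)\big(\phi^I\,G(y,\cdot)\big),\\
(\Theta_I^0(G)u)(y)(\phi)&=u(y_0I)\big(\phi(Iz_0)\,G(y,\cdot)\big).
\end{aligned}$$

To bound them, let $g(y)$ be the operator $\phi\mapsto\phi\,G(y,\cdot)$ on $Y$. If $y$ and $y'$ share their last $k$ symbols, then $G(y,\cdot)-G(y',\cdot)$ has supremum at most $|G|_4\theta^{4k}$. Its $j$-th variation is at most $2|G|_4\theta^{4\max(j,k)}\le2|G|_4\theta^{2j+2k}$. By (4.3), $\|g\|_\infty\le C|G|_4$ and $\operatorname{var}_kg\le C|G|_4\theta^{2k}$. By (4.3) again, multiplication by $g^*$ has norm at most $C|G|_4$ on $B$. Using (4.2) in both variables, we obtain
$$\|\Theta_I(G)\|\le C|G|_4,\qquad \|\Theta_I(G)-\Theta_I^0(G)\|\le C\theta^{|I|}|G|_4. \tag{4.4}$$

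Suppose that $G(y,z)=G_1(y)G_2G_3(z)$ with $G_2$ constant. Define a column vector $c(u)$ by $a\,c(u)=u(y_0I)(aG_3)$ for all constant rows $a$. Then
$$(\Theta_I^0(G)u)(y)(\phi)=\phi(Iz_0)G_1(y)G_2\,c(u). \tag{4.5}$$
In this case the rank of $\Theta_I^0(G)$ is at most that of $G_2$.

Define $T_i=\Theta_i(M_i)$. By (4.1), $T_I=\Theta_I(M_I)$ for every word $I$. For $v\in\mathbb K^d$, let $e(z,v)\in B$ be the constant function of $y$ whose value is $\phi\mapsto\phi(z)v$. Then $\|e(z,v)\|=\|v\|$ and
$$(T_Ie(z,v))(y)(\phi)=\phi(Iz)M_I(y,z)v. \tag{4.6}$$

For ergodic $\mu$, let $\lambda(\mu)=\lambda_1(\mu)\ge\dots\ge\lambda_d(\mu)$ be the almost sure growth rates of the singular values of $M^n$, and put $\lambda_{d+1}(\mu)=-\infty$.

**Lemma 4.2.** (i) *$P_T=P$, and $\lambda_T(\mu)=\lambda(\mu)$ for every ergodic $\mu$.*

(ii) *$T$ is quasi-compact at every $q>0$.*

(iii) *If $\mu$ is ergodic and $\lambda_2(\mu)<\lambda_1(\mu)$, there is $\delta>0$ such that $\omega(T_{x_1\cdots x_n})\le e^{n(2\lambda(\mu)-\delta)}$ with $\mu$-probability tending to $1$.*

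**Proof.** By (4.6) and (4.4), $s(I)\le\|T_I\|\le Cb(I)$. So (i) follows from Lemma 4.1.

Let $|I|=n$ and $\ell=\lfloor n/3\rfloor$, and write $I=I_1I_2I_3$ with $|I_1|=|I_2|=\ell$. By (4.1),
$$M_I(y,z)=M_{I_1}(y,I_2I_3z)\,M_{I_2}(yI_1,I_3z)\,M_{I_3}(yI_1I_2,z).$$
Let $G_1(y)$ be the first factor with $z=z_0$. Let $G_2$ be the second with $(y,z)=(y_0,z_0)$, and let $G_3(z)$ be the third with $y=y_0$.

The difference between the $j$-th factor and $G_j$ has supremum at most $b(I_j)\theta^{5\ell}$, and $k$-th variation at most $2b(I_j)\theta^{5\max(k,\ell)}$. Its $|\cdot|_4$-norm is therefore at most $3\theta^\ell b(I_j)$. Hence (4.4) gives
$$\|T_I-\Theta_I^0(G_1G_2G_3)\|\le C\theta^\ell\,b(I_1)b(I_2)b(I_3).$$
By (4.5), the right side bounds $\chi(T_I)$. By Lemma 4.1, $\sum_{|I|=n}\chi(T_I)^q$ has exponential growth rate at most $P(q)+\frac q3\log\theta$. This proves (ii).

For (iii), take $I=x_1\cdots x_n$ and choose $y_0,z_0$ so that $x=y_0.Iz_0$. Then $G_2=M^\ell(\sigma^\ell x)$. Let $\kappa$ be its distance from the matrices of rank at most one, that is, its second singular value. By (4.4) and (4.5), $T_I$ is within
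$$C\,b(I_1)b(I_3)\big(\theta^\ell b(I_2)+\kappa\big)$$
of an operator of rank at most one.

Fix $0<\eta<\lambda_1(\mu)-\lambda_2(\mu)$. For each $\varepsilon>0$, with probability tending to $1$ we have
$$\kappa\le e^{\ell(\lambda(\mu)-\eta)},\qquad b(I_j)\le e^{|I_j|(\lambda(\mu)+\varepsilon)},\qquad \|T_I\|\le e^{n(\lambda(\mu)+\varepsilon)}.$$
Here we used Lemma 4.1 and the invariance of $\mu$. Now (3.8) with small $\varepsilon$ proves (iii). $\square$

**Proof of Theorem 1.1.** Apply Proposition 2.3 to $T$. Each of the finitely many critical factors has exactly one equilibrium state, by Proposition 3.5. By Lemma 4.2(i), these are precisely the ergodic equilibrium states of $M$. Formula (3.6) for each critical factor gives the existence of $R_{\mu_j}$ near $1$, and also (1.3).

It remains to show that $R_\mu$ is analytic near $1$ for $\mu=\mu_j$. Choose $r$ with $\lambda_1(\mu)=\dots=\lambda_r(\mu)>\lambda_{r+1}(\mu)$, and consider the Hölder continuous function $\wedge^rM$. For every invariant $\nu$, its top exponent is at most $r\lambda(\nu)$, with equality for $\nu=\mu$. Hence $\mu$ is an equilibrium state of $\wedge^rM$ at $q/r$. Moreover the top exponent of $\wedge^rM$ with respect to $\mu$ is simple.

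Apply the construction of this section and Proposition 2.3 to $\wedge^rM$ at $q/r$. We obtain an irreducible critical factor $T'$ whose equilibrium state is $\mu$. In particular $\lambda_{T'}(\mu)=r\lambda(\mu)$. Since $\omega$ does not increase on passing to a factor, Lemma 4.2(iii) and Kingman's theorem show that $T'$ satisfies the hypothesis of Proposition 3.6. So $P_{T'}$ is analytic near $q/r$. By (3.6),
$$R_\mu(t)=P_{T'}(tq/r)-tP_{T'}(q/r)$$
for $t$ near $1$, and this is analytic. $\square$

**Proof of Theorem 1.2.** Near each $q>0$, formula (1.3) expresses $P$ as the maximum of $k$ analytic functions. Any two of them either coincide near $q$ or differ at every point of a punctured neighbourhood of $q$. So $P$ is analytic on a punctured neighbourhood of $q$, and at $q$ itself if $k=1$. $\square$

**Proof of Corollary 1.3.** By Theorem 1.2, it suffices to check that the equilibrium state is unique. In the second case this is proved in [FK], and it is also Proposition 3.5 with $B=\mathbb K^d$.

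In the first case, [FL, Theorem 3.2] gives an ergodic measure $\mu_q$ such that $\mu_q[I]$ is comparable to $e^{-|I|P(q)}\|M_I\|^q$, uniformly over admissible words. Let $\nu$ be an equilibrium state. The proof of (3.7) shows that a union of $n$-cylinders of $\nu$-measure at least $\beta>0$ has $\mu_q$-measure bounded below independently of $n$. Hence $\nu\ll\mu_q$, and so $\nu=\mu_q$. $\square$

## 5. Invertible matrices

In this section $X=\Sigma_A$ and $M$ takes values in $GL_d(\mathbb K)$. We keep the tuple $T$ of Section 4, but $s(I)$ is again the supremum over the cylinder in $\Sigma_A$.

Now $M_I(y,z)=M_I(z)$ does not depend on $y$. For $z\in\Sigma_A$, (4.6) reads
$$T_Ie(z,v)=e(Iz,M_I(z)v),$$
and this vanishes unless $Iz\in\Sigma_A$. So the closed span $B_0$ of the vectors $e(z,v)$ with $z\in\Sigma_A$ is invariant. We have $s(I)\le\|T_I\|_{B_0}\le\|T_I\|$, and $T_I$ vanishes on $B_0$ if $I$ is not admissible. Thus Lemma 4.2(i) and (ii) hold for the restriction of $T$ to $B_0$.

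For admissible $I$, choose $z_0$ with $z_I=Iz_0\in\Sigma_A$, and put $\eta_I=\theta^{|I|}b(I)$. By (4.4) and (4.5), for each $u\in B_0$ there is $c\in\mathbb K^d$ with
$$\|T_Iu-e(z_I,c)\|\le C\eta_I\|u\|. \tag{5.1}$$

For an invariant subspace $V\subset B_0$ and $z\in\Sigma_A$, define $E_V(z)=\{v\in\mathbb K^d:e(z,v)\in V\}$.

**Lemma 5.1.** *The family $E_V$ has constant dimension, is Hölder continuous, and satisfies $M(x)E_V(\sigma x)=E_V(x)$. Moreover*
$$\operatorname{dist}(v,E_V(z))\le C\operatorname{dist}(e(z,v),V). \tag{5.2}$$
*If $V'\subset V$ is invariant and $E_{V'}=E_V$, then $P_{V/V'}(q)<P(q)$ for every $q>0$.*

**Proof.** If $z$ and $z'$ share their first $k$ symbols, then $\|e(z,v)-e(z',v)\|\le\theta^k\|v\|$. So $E_V$ has closed graph, and the set where its dimension is largest is closed.

By invariance, $M(x)E_V(\sigma x)\subset E_V(x)$. Since $M(x)$ is invertible, that closed set contains all preimages of its points. As $A$ is primitive, it is all of $\Sigma_A$. Hence $E_V$ has constant dimension and is continuous, and the inclusion is an equality.

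The function $\operatorname{dist}(e(z,v),V)$ is continuous and positive on the compact set of pairs with $v\perp E_V(z)$ and $\|v\|=1$. This proves (5.2). For $z,z'$ as above and $v\in E_V(z')$, it gives $\operatorname{dist}(v,E_V(z))\le C\theta^k\|v\|$. So $E_V$ is Hölder continuous.

Finally let $u\in V$ be a unit vector. By (5.1) and (5.2), $c$ is within $C\eta_I$ of $E_V(z_I)=E_{V'}(z_I)$. Hence $\operatorname{dist}(T_Iu,V')\le C\eta_I$, and Lemma 4.1 gives $P_{V/V'}(q)\le P(q)+q\log\theta$. $\square$

**Proof of Theorem 1.4.** Apply Proposition 2.3 to the tuple on $B_0$. By Lemma 5.1, $\dim E_{V_j}>\dim E_{V_{j-1}}$ at each critical factor. So there are at most $d$ critical factors, and hence at most $d$ ergodic equilibrium states.

Suppose that $M$ is irreducible. Then there is exactly one critical factor $V/V'$, and it has $E_{V'}=0$ and $E_V=\mathbb K^d$. In particular $V=B_0$. The equilibrium state $\mu_q$ is therefore unique, and $P$ is analytic by Theorem 1.2.

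To prove (1.4), rescale $M$ so that $P(q)=0$, and let $T'$ be the tuple on $B_0/V'$. By (5.2), the norm of $e(z,v)$ in $B_0/V'$ is comparable to $\|v\|$. Hence $s(I)\le C\|T'_I\|$. Full support now follows from the remark after (3.4), and the second inequality in (1.4) follows from Proposition 3.4(i).

For the first inequality, apply (5.1) to a word $K$ and a unit vector $u$. The resulting vector $c$ satisfies $\|c\|\le C(\|T'_K\|+\eta_K)$. Therefore
$$\|T'_IT'_K\|\le Cs(I)\|T'_K\|+C_I\,\eta_K,$$
where $C$ does not depend on $I$. By Lemma 4.1, $\sum_K\eta_K^q<\infty$, so the last term contributes nothing to the average over $K$. Thus $\Psi(T'_I)\le\langle\|T'_IT'_K\|^q\rangle_K\le Cs(I)^q$. With (3.4), this completes (ii).

It remains to write $P$ as a maximum when $M$ has a proper invariant family $E$. Applying the Gram–Schmidt process on each cylinder of a fixed large length, choose a Hölder continuous family of unitary matrices $U(x)$ whose first columns span $E(x)$. Then $U(x)^{-1}M(x)U(\sigma x)$ is block triangular, with invertible Hölder continuous diagonal blocks. The proof of Lemma 2.2 shows that $P$ is the larger of their two pressures. Induction on $d$ and (ii) complete (i). $\square$

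## 6. Examples and remarks

**Example 6.1.** Let $m=d$, and let $M_i$ be the diagonal matrix with $2$ in position $i$ and $1$ in the other diagonal positions. On the full shift, each diagonal position contributes a different Bernoulli equilibrium state. So the bound in Theorem 1.4 is attained.

For singular matrices, take $d=1$, with $M(x)=1$ if $x_1=x_2$ and $M(x)=0$ otherwise. Each of the $m$ fixed points then carries an equilibrium state.

**Example 6.2.** We show that Theorem 1.4 fails on $\{1,\dots,m\}^{\mathbb Z}$, $m\ge2$, even for $SL_2(\mathbb R)$. The construction turns an expanding direction onto a contracting one, a device familiar from examples without fiber bunching such as that of [BV]. Put
$$D=\begin{pmatrix}2&0\\0&\frac12\end{pmatrix},\quad Q=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad L_n=\begin{pmatrix}1&0\\-2^{-n}&1\end{pmatrix},\quad U_n=\begin{pmatrix}1&2^{-n}\\0&1\end{pmatrix},$$
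with $L_\infty=U_\infty=\mathrm{Id}$. Let $n(x)\le\infty$ be the length of the maximal run of equal symbols of $x$ that contains position $1$. Define $M(x)$ to be $D$, multiplied on the left by $QL_{n(x)}$ if $x_0\ne x_1$, and on the right by $U_{n(x)}$ if $x_1\ne x_2$.

If $x$ and $x'$ agree on $[-k,k]$, then either $n(x)=n(x')$ or both are at least $k$. So $M$ is Hölder continuous. Its product over a complete run of length $n$ is
$$QL_nD^nU_n=\begin{pmatrix}1&0\\2^n&1\end{pmatrix}.$$
For an ergodic measure not carried by a fixed point, the successive run lengths satisfy $n_k=o(k)$ almost surely, by the ergodic theorem. The product over $k$ complete runs has norm at most $1+\sum_{j\le k}2^{n_j}=e^{o(k)}$, so the exponent is $0$. At each fixed point the exponent is $\log2$. By (1.2),
$$P(q)=\max\{\log m,\ q\log2\}.$$
There are $m$ ergodic equilibrium states for $q>\log_2m$, and $m+1$ at $q=\log_2m$.

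**Example 6.3.** Let $M_1=D$ and $M_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ on the full shift, and define $P$ by (1.1) for all real $q$. Both sets of hypotheses in Corollary 1.3 hold.

Every product has one nonzero entry in each row and column. So for $q>0$, $e^{P(q)}$ is the spectral radius of $\begin{pmatrix}2^q&1\\1&2^{-q}\end{pmatrix}$, which is $2^q+2^{-q}$. All products have norm at least $1$, so convexity gives $P(q)=\log2$ for $q\le0$. Thus $P$ is not analytic at $0$. Another example of this kind is given in [H].

For $q<0$ even differentiability can fail under (H1) and (H2); see [FL, Section 4]. Hölder continuity cannot be weakened to continuity in Theorem 1.2, already for $d=1$, by the flexibility theorem of Kucherenko and Quas [KQ].

Corollary 1.3 applies to the measures that motivated [FL]. Feng [F1] showed that, for $q>0$, the $L^q$-spectrum of an equicontractive self-similar measure of finite type on the line is a constant multiple of the pressure of a finite family of non-negative matrices with irreducible sum. These spectra are therefore real analytic on $(0,\infty)$. This includes the Bernoulli convolutions associated with Pisot numbers.

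We end with two questions. First, Bochi and Morris [BM] proved that the singular value function $\varphi^s$ has finitely many ergodic equilibrium states when the matrices are invertible and (H1) holds on the full shift. For $s=k+a/b<d$, with integers $k\ge0$ and $0\le a<b$, the tensor power device recalled in [BM] gives
$$\varphi^s(M)=\big\|(\wedge^kM)^{\otimes(b-a)}\otimes(\wedge^{k+1}M)^{\otimes a}\big\|^{1/b}.$$
So Theorem 1.1 gives finiteness for every Hölder continuous $M$ and every rational $s\in(0,d)$ at which the pressure is finite. We have not proved this for irrational $s$. Second, we do not know whether the second inequality in (1.4) can be improved to $\mu_q[I]\ge C^{-1}e^{-nP(q)}s(I)^q$.
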